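\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Scalar curvature of contractible 4-manifolds]{Contractible $4$-manifolds with nonnegative or uniformly positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
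We show that a complete oriented $4$-manifold whose scalar curvature is nonnegative outside a compact set is exhausted by domains bounded by graph manifolds. Hence a compact contractible smooth $4$-manifold whose interior carries such a metric is homeomorphic to the ball, unless its boundary is a graph manifold with an aspherical summand. For infinitely many Mazur manifolds the interior carries no such metric.

We also construct uncountably many contractible $4$-manifolds, none homeomorphic to $\R^4$, that carry complete metrics of uniformly positive scalar curvature. This answers a question of Chang--Weinberger--Yu and Chodosh--Maximo--Mukherjee in the negative.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study how far a lower bound on the scalar curvature $R$ of a complete metric determines the topology of a contractible $4$-manifold. In dimension three the answer is known. A complete contractible $3$-manifold is diffeomorphic to $\R^3$ if $R\geq 1$, by Chang--Weinberger--Yu \cite{CWY}, and even if $R\geq 0$, by recent work of You--Zhang \cite{YZ}.

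In dimension four, Chodosh--Maximo--Mukherjee \cite[Theorems 1.1 and 1.2]{CMM} considered the \emph{tame} case, in which the manifold is the interior of a compact contractible smooth $4$-manifold $W$. They proved that a complete metric with $R\geq 1$ forces $W$ to be homeomorphic to $B^4$. They obtained a diffeomorphism when $W$ is a \emph{Mazur manifold}, that is, when it is built from one handle of each index $0$, $1$ and $2$. By Wang--Zhu \cite{WZ}, it is enough that $R$ be positive with at most $C$-quadratic decay for some $C>\frac34$. An--Yoon \cite{AY} recognize $\R^4$ up to homeomorphism without tameness, assuming instead nonnegative Ricci curvature and Euclidean volume growth.

The theorem of \cite{CMM} has two hypotheses, uniform positivity and tameness, and we examine both. First, apart from one class of boundaries, $R\geq 1$ can be weakened to $R\geq 0$.

\begin{theorem}\label{thm:ball}
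Let $W$ be a compact contractible smooth $4$-manifold whose interior carries a complete metric with $R\geq 0$ outside a compact set. Then either $W$ is homeomorphic to $B^4$, or $\partial W$ is a graph manifold with an aspherical prime summand.

In particular, if $\pi_1(\partial W)$ does not contain $\Z^2$, then $W$ is homeomorphic to $B^4$, and it is diffeomorphic to $B^4$ if it is a Mazur manifold.
\end{theorem}

By a \emph{graph manifold} we mean a closed oriented $3$-manifold, not necessarily prime, whose geometric decomposition has no hyperbolic piece. Theorem \ref{thm:ball} comes from the following obstruction, which involves neither contractibility nor the smooth structure.

\begin{theorem}\label{thm:tame}
Let $(M^4,g)$ be complete and oriented, with $R\geq0$ outside a compact set. If $M$ is homeomorphic to the interior of a compact topological manifold $W$, then every component of $\partial W$ is a graph manifold.
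\end{theorem}

Unlike in the uniformly positive case, $\partial W$ need not admit positive scalar curvature (PSC). The product of a paraboloid and a flat $2$-torus has $R>0$ and $\partial W=T^3$.

\begin{corollary}\label{cor:mazur}
There are infinitely many Mazur manifolds whose interiors carry no complete metric with $R\geq 0$. Each of these Mazur manifolds has a PSC metric with minimal boundary.
\end{corollary}

To our knowledge, these are the first contractible $4$-manifolds shown to have no complete PSC metric. They also separate two conditions compared by S.~Chen \cite[\S1]{Chen}, who notes that no such example was known in dimension at least four. Behind these results is an analogue for $R\geq 0$ of Gromov's exhaustion theorem for $R\geq 1$ (see \cite[\S3.7.2]{Gromov23} and \cite[Proposition 3.1]{CMM}).

\begin{theorem}\label{thm:exhaustion}
Let $(M^4,g)$ be complete, connected, non-compact and oriented, with $R\geq 0$ outside a compact set. Then $M$ has an exhaustion by compact smooth domains whose boundary components are all graph manifolds.
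\end{theorem}

We turn to tameness. It is asked in \cite[Question 1.5]{CMM}, following \cite{CWY}, whether $\R^4$ is the only contractible $4$-manifold with a complete metric of uniformly positive scalar curvature. The answer is no, even up to homeomorphism and even with bounded geometry. So tameness cannot be dropped from the theorem of \cite{CMM}.

\begin{theorem}\label{thm:wild}
There are uncountably many pairwise non-homeomorphic contractible smooth $4$-manifolds that carry complete metrics with $R\geq 1$ and are not simply connected at infinity.

Moreover, for every $n\geq 4$ there is a contractible smooth $n$-manifold, not homeomorphic to $\R^n$, that carries a complete metric with $R\geq 1$, bounded curvature and positive injectivity radius.
\end{theorem}

For $n\geq 6$, contractible manifolds other than $\R^n$ with complete metrics of uniformly positive scalar curvature were found earlier by Deng \cite{Deng} and Sweeney \cite{Sweeney}. The new dimensions are $4$ and $5$. Together with \cite{CWY}, Theorem \ref{thm:wild} shows that such manifolds exist exactly when $n\geq 4$.

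We have not been able to exclude the second alternative in Theorem \ref{thm:ball}. It is excluded in \cite{CMM} when $R\geq 1$, but the following remains open.

\begin{question}
Let $W$ be a compact contractible $4$-manifold bounded by an aspherical graph manifold, such as the Brieskorn sphere $\Sigma(2,5,7)$. Can its interior carry a complete metric with $R\geq 0$?
\end{question}

\subsection{On dimension three}
The proof of Theorem \ref{thm:exhaustion} also shows that a complete oriented $3$-manifold with $R\geq 0$ outside a compact set is exhausted by domains bounded by spheres and tori (Remark \ref{rem:3d}). Exhaustions of this kind were obtained by Chodosh--Lai--Xu \cite{CLX} under bounded geometry, using inverse mean curvature flow. You--Zhang \cite{YZ} obtained them for one-ended manifolds with finite first Betti number and $R\geq 0$ everywhere, using Green functions. See also Lott \cite{Lott}. The arguments of \cite{CLX,YZ} apply the Gauss--Bonnet theorem along a family of level surfaces, which ties them to dimension three.

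\subsection{Outline of techniques}
To confine a $\mu$-bubble to a band, one gives up some scalar curvature. When $R\geq 1$ it suffices to make this loss small pointwise. When $R\geq 0$ we make it small in an integral norm on the bubble. We weight the area by $\psi^2$, where $4\Delta\psi=\psi^3$ outside a compact set. The loss is then at most a constant multiple of $\psi^2$, so its integral is controlled by the weighted area being minimized. The main point, Lemma \ref{lem:weight}, is that on \emph{every} complete manifold there are enclosing hypersurfaces of arbitrarily small weighted area. In dimension four the bubble therefore has almost nonnegative Yamabe constant, and Perelman's work rules out hyperbolic pieces.

Weighted $\mu$-bubbles come from \cite{Gromov23,CL}, and the quantity $R-4\Delta\psi/\psi$ is Perelman's weighted scalar curvature. The Yamabe invariant and simplicial volume of a hypersurface are also combined by Chen--Jin \cite{CJ}, to prove a volume bound in a closed $4$-manifold.

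The examples in Theorem \ref{thm:wild} imitate the Whitehead manifold \cite{Whitehead}. They are infinite chains of closed PSC manifolds summed along circles. For $n\geq4$ a circle has codimension at least three, so the surgery theorem applies.

\subsection{Organization}
Section \ref{sec:overview} collects what we need about $3$-manifolds. Section \ref{sec:mu} proves Theorem \ref{thm:exhaustion}, and Section \ref{sec:tame} deduces Theorems \ref{thm:ball} and \ref{thm:tame} and Corollary \ref{cor:mazur}. Section \ref{sec:wild}, which can be read on its own, proves Theorem \ref{thm:wild}.

\section{Overview of results on closed $3$-manifolds}\label{sec:overview}

Write $\|Y\|$ for the simplicial volume of a closed connected oriented manifold $Y$. A continuous map $Y'\to Y$ of degree $d$ gives $\|Y'\|\geq |d|\,\|Y\|$; see \cite{Gromov82}. Let $v_3$ be the volume of the regular ideal hyperbolic tetrahedron.

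\begin{proposition}\label{prop:perelman}
Let $Y$ be a closed connected oriented $3$-manifold.
\begin{enumerate}
\item The total volume of the hyperbolic pieces of $Y$ equals $v_3\|Y\|$. In particular, $Y$ is a graph manifold if and only if $\|Y\|=0$.
\item Every metric on $Y$ with $R\geq -6$ has volume at least $v_3\|Y\|$.
\end{enumerate}
\end{proposition}

Given geometrization, (1) is due to Gromov, Thurston and Soma \cite{Gromov82,Thurston,Soma}. Statement (2) is due to Perelman \cite{Perelman}; see \cite[\S93]{KL} and \cite{AST}. We use them in the following form.

\begin{corollary}\label{cor:gap}
There is a universal $\varepsilon_0>0$ with the following property. Let $(Y,\gamma)$ be a closed connected oriented Riemannian $3$-manifold. Suppose that $V\in C^\infty(Y)$ satisfies $\|V\|_{L^{3/2}}<\varepsilon_0$ and
\[
\int_Y 4|\nabla\varphi|^2+(R_\gamma+V)\varphi^2\geq 0\qquad\text{for all }\varphi\in C^\infty(Y).
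\]
Then $Y$ is a graph manifold.
\end{corollary}

\begin{proof}
By the Margulis lemma, there is $v_0>0$ such that every complete hyperbolic $3$-manifold has volume at least $v_0$. Put $\varepsilon_0=6v_0^{2/3}$. H\"older's inequality bounds the Yamabe constant:
\[
\mathcal Y:=\inf_{\varphi\not\equiv0}\frac{\int_Y 8|\nabla\varphi|^2+R_\gamma\varphi^2}{\|\varphi\|_{L^6}^2}\geq-\|V\|_{L^{3/2}}>-\varepsilon_0 .
\]
If $\mathcal Y<0$, then $\gamma$ is conformal to a metric with $R=-6$ and volume $(|\mathcal Y|/6)^{3/2}<v_0$. If $\mathcal Y\geq0$, then $\gamma$ is conformal to a metric with $R\geq0$, which we scale to have volume less than $v_0$. In both cases Proposition \ref{prop:perelman} shows that the hyperbolic pieces have total volume less than $v_0$. So there are none.
\end{proof}

We also need the topological part of \cite{CMM}, which rests on work of Ozsv\'ath--Szab\'o, Taubes, Freedman and Gabai.

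\begin{proposition}[{\cite[Corollary 2.3 and \S4]{CMM}}]\label{prop:CMM}
Let $W$ be a compact contractible smooth $4$-manifold such that $\partial W$ admits a PSC metric. Then $W$ is homeomorphic to $B^4$. If $W$ is a Mazur manifold, then it is diffeomorphic to $B^4$.
\end{proposition}

\section{Exhaustions via weighted $\mu$-bubbles}\label{sec:mu}

The next proposition makes no curvature assumption. We draw its consequences before proving it.

\begin{proposition}\label{prop:slice}
Let $(M^n,g)$ be complete, connected and non-compact, with $3\leq n\leq7$. Fix a compact set $K\subset M$, an exponent $q\in[1,\infty)$ and $\varepsilon>0$. Then there are a compact smooth domain $\Omega$ containing $K$ in its interior, and a smooth function $V>0$ on $\Sigma=\partial\Omega$, such that $\|V\|_{L^q(\Sigma)}<\varepsilon$ and
\begin{equation}\label{eq:spectral}
\int_\Sigma 4|\nabla_\Sigma\varphi|^2+(R_\Sigma+V)\varphi^2\geq\int_\Sigma R_M\,\varphi^2\qquad\text{for all }\varphi\in C^\infty(\Sigma).
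\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:exhaustion}]
Let $K$ be any compact set containing $\{R_M<0\}$. Apply Proposition \ref{prop:slice} with $q=\frac32$ and $\varepsilon=\varepsilon_0$. The right side of \eqref{eq:spectral} is nonnegative, so Corollary \ref{cor:gap} applies to each component of $\partial\Omega$. Repeating this for larger and larger sets $K$ gives the exhaustion.
\end{proof}

\begin{remark}\label{rem:3d}
Suppose that $n=3$ and $R_M\geq0$ outside $K$. Take $q=1$ and $\varepsilon=4\pi$, and let $\varphi$ be the indicator function of a component $\Sigma'$ of $\Sigma$. Then \eqref{eq:spectral} gives $4\pi\chi(\Sigma')>-4\pi$. If $M$ is oriented, $\Sigma'$ is therefore a sphere or a torus.
\end{remark}

\begin{remark}
Suppose that $5\leq n\leq7$ and $R_M\geq0$ outside $K$. Taking $q=\frac{n-1}2$ and applying H\"older's inequality as in Corollary \ref{cor:gap}, we find that every component of $\Sigma$ has Yamabe constant greater than $-\varepsilon$.
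\end{remark}

For the rest of this section, $M$ is as in Proposition \ref{prop:slice}. Since $g$ is complete, smoothing a distance function gives a smooth proper function $\rho:M\to[0,\infty)$ with $|\nabla\rho|\leq1$.

\subsection{The weight}

\begin{lemma}\label{lem:weight}
There is a smooth function $\psi:M\to(0,1]$ with $4\Delta\psi\leq\psi^3$ and the following property. For every compact $K'\subset M$ and every $\eta>0$, there is a compact smooth domain $D$ containing $K'$ in its interior such that
\[
\int_{\partial D}\psi^2<\eta .
\]
\end{lemma}

\begin{proof}
Fix $f\in C_c^\infty(M)$ with $0\leq f\leq1$ and $m:=\int_Mf>0$. Let $U_1\subset U_2\subset\cdots$ be an exhaustion of $M$ by compact smooth domains containing the support of $f$. The constants $0$ and $1$ are a subsolution and a supersolution of the problem
\[
4\Delta\psi_j=\psi_j^3-f\quad\text{in }U_j,\qquad\psi_j=0\quad\text{on }\partial U_j .
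\]
So it has a smooth solution with $0\leq\psi_j\leq1$.

We use two standard estimates from the $L^1$ theory of such equations (cf.\ \cite{BS,BG}). The outward normal derivative of $\psi_j$ is nonpositive, so integrating the equation gives $\int\psi_j^3\leq m$. For $\delta>0$, testing the equation with $\min(\psi_j,\delta)$ gives
\[
4\int_{\{\psi_j<\delta\}}|\nabla\psi_j|^2\leq\int f\min(\psi_j,\delta)\leq m\delta .
\]
By interior elliptic estimates, a subsequence converges smoothly on compact sets to a solution of $4\Delta\psi=\psi^3-f$ with $0\leq\psi\leq1$. Since $f\not\equiv0$, the strong maximum principle gives $\psi>0$. By Fatou's lemma,
\begin{equation}\label{eq:L1}
\int_M\psi^3\leq m,\qquad\int_{\{\psi<\delta\}}|\nabla\psi|^2\leq\frac{m\delta}4 .
\end{equation}
In particular $e(\delta):=\int_{\{\psi<\delta\}}\psi^3$ tends to zero as $\delta\to0$, by dominated convergence.

Choose smooth functions $\alpha,\beta:\R\to[0,1]$ as follows. The function $\alpha$ vanishes on $(-\infty,\frac12]$, equals $1$ on $[1,\infty)$, and has $|\alpha'|\leq4$. The function $\beta$ equals $1$ on $(-\infty,1]$, vanishes on $[2,\infty)$, and has $|\beta'|\leq2$. For $\delta<\min_{K'}\psi$ and $L>\max_{K'}\rho$, put
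\[
u=\alpha(\psi/\delta)\,\beta(\rho/L).
\]
Then $u$ has compact support and equals $1$ on $K'$. By the Cauchy--Schwarz inequality and \eqref{eq:L1},
\begin{align*}
\int_M\psi^2|\nabla u|
&\leq\frac4\delta\int_{\{\psi<\delta\}}\psi^2|\nabla\psi|+\frac2L\int_{\{\psi\geq\delta/2\}}\psi^2\\
&\leq\frac4\delta\,\bigl(\delta\,e(\delta)\bigr)^{1/2}\Bigl(\frac{m\delta}4\Bigr)^{1/2}+\frac{4m}{L\delta}
=2\sqrt{m\,e(\delta)}+\frac{4m}{L\delta}.
\end{align*}
Choose first $\delta$ small and then $L$ large, so that this is less than $\eta$. By the coarea formula and Sard's theorem, some regular value $t\in(0,1)$ of $u$ satisfies $\int_{\{u=t\}}\psi^2<\eta$. Take $D=\{u\geq t\}$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:slice}}
The order of the choices matters. The inner barrier is fixed first, then a competitor of small weighted area, and last the outer barrier.

\begin{proof}[Proof of Proposition \ref{prop:slice}]
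Let $\psi$ be given by Lemma \ref{lem:weight}.

\emph{Step 1: the prescribing function.}
Fix a regular value $s$ of $\rho$ such that $\{\rho<s\}$ is non-empty and contains $K$. Choose a smooth function $k:(s,\infty)\to[0,\infty)$ with $k(t)=2/(t-s)$ for $t\leq s+1$ and $k(t)=0$ for $t\geq s+2$. Put $h_+=k(\rho)$. Then $h_+^2-2|\nabla h_+|\geq0$ except on the compact set $\{s+1\leq\rho\leq s+2\}$. Hence there is $\Lambda\geq1$ such that
\[
h_+^2-2|\nabla h_+|\geq-\Lambda\psi^2\qquad\text{on }\{\rho>s\}.
\]
Put $V=(\Lambda+1)\psi^2$. By Lemma \ref{lem:weight}, there is a compact smooth domain $D$ containing $\{\rho\leq s+2\}$ in its interior with
\begin{equation}\label{eq:competitor}
\int_{\partial D}\psi^2<\Bigl(\frac{\varepsilon}{\Lambda+1}\Bigr)^q .
\end{equation}

Next fix $s'>\max(s+2,\max_D\rho)$ and a smooth function $\theta:\R\to[0,1]$ that vanishes on $(-\infty,s']$ and equals $1$ on $[s'+1,\infty)$. For a regular value $T>s'+2$ of $\rho$, put
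\[
h_-=-\frac{2\,\theta(\rho)}{T-\rho}\qquad\text{on }\{\rho<T\}.
\]
Then $h_-^2-2|\nabla h_-|\geq0$ except on the compact set $\{s'\leq\rho\leq s'+1\}$. On that set $|\nabla h_-|\to0$ uniformly as $T\to\infty$. Fix $T$ so large that $2|\nabla h_-|\leq\psi^2$ there.

On the band $N=\{s<\rho<T\}$, let $h=h_++h_-$. The two summands have disjoint supports. Since $4\Delta\psi\leq\psi^3$, we obtain
\begin{equation}\label{eq:loss}
h^2-2|\nabla h|-\frac{4\Delta\psi}{\psi}\geq-V\qquad\text{on }N.
\end{equation}
Moreover,
\begin{equation}\label{eq:sign}
h\geq0\quad\text{on }N\cap D,\qquad h\leq0\quad\text{on }N\sm D .
\end{equation}

\emph{Step 2: the minimizer and its area.}
Among Caccioppoli sets $\Omega\subset M$ with $\Omega\triangle D\Subset N$, we minimize
\[
\mathcal A(\Omega)=\int_{\partial^*\Omega}\psi^2-\int_N(\chi_\Omega-\chi_D)\,h\,\psi^2 .
\]
A minimizer with smooth boundary exists by the argument of \cite[Proposition 12]{CL}, which does not need $N$ to be connected. Indeed, the level sets of $\rho$ near $\partial N$ have bounded weighted mean curvature, while $h\to+\infty$ as $\rho\to s$ and $h\to-\infty$ as $\rho\to T$. So for a small fixed $\tau>0$, adding $\{\rho<s+\tau\}$ to a competitor and removing $\{\rho>T-\tau\}$ does not increase $\mathcal A$. Compactness in $BV$ then gives a minimizer, and its boundary is smooth because $n\leq7$.

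Let $\Omega$ be the closure of this minimizer and put $\Sigma=\partial\Omega\subset N$. Then $\Omega$ is compact and contains $K$ in its interior. By \eqref{eq:sign}, we have $(\chi_\Omega-\chi_D)h\leq0$. Therefore
\[
\int_\Sigma\psi^2\leq\mathcal A(\Omega)\leq\mathcal A(D)=\int_{\partial D}\psi^2 .
\]
Since $\psi\leq1$ and $q\geq1$, it follows from \eqref{eq:competitor} that
\[
\int_\Sigma V^q\leq(\Lambda+1)^q\int_\Sigma\psi^2<\varepsilon^q .
\]

\emph{Step 3: stability.}
Put $w=2\log\psi$. Let $\nu$ be the outward unit normal of $\Sigma$, with second fundamental form $A$ and mean curvature $H$. The first variation gives $H+\partial_\nu w=h$. The second variation gives, for all $\phi\in C^\infty(\Sigma)$,
\begin{equation}\label{eq:stability}
\int_\Sigma\bigl(|\nabla_\Sigma\phi|^2+P\phi^2\bigr)\psi^2\geq0,
\end{equation}
where
\[
P=\nabla^2w(\nu,\nu)-\Ric(\nu,\nu)-|A|^2-\partial_\nu h .
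\]
We rewrite $P$ using the identities
\begin{align*}
2\Ric(\nu,\nu)+2|A|^2&=R_M-R_\Sigma+|A|^2+H^2,\\
\nabla^2w(\nu,\nu)&=\Delta w-\Delta_\Sigma w-H\,\partial_\nu w,\\
H^2+2H\,\partial_\nu w&=h^2-|\nabla w|^2+|\nabla_\Sigma w|^2 .
\end{align*}
We also have $2\Delta w+|\nabla w|^2=4\Delta\psi/\psi$, and likewise on $\Sigma$. Together with \eqref{eq:loss}, these give
\begin{align*}
2P&=\Bigl(R_\Sigma-\frac{4\Delta_\Sigma\psi}\psi\Bigr)-\Bigl(R_M-\frac{4\Delta\psi}\psi\Bigr)-|A|^2-h^2-2\partial_\nu h\\
&\leq R_\Sigma-\frac{4\Delta_\Sigma\psi}\psi-R_M+V .
\end{align*}
Given $\varphi\in C^\infty(\Sigma)$, take $\phi=\varphi/\psi$. Integration by parts shows that
\[
I:=\int_\Sigma\psi^2|\nabla_\Sigma\phi|^2=\int_\Sigma|\nabla_\Sigma\varphi|^2+\frac{\Delta_\Sigma\psi}\psi\,\varphi^2 .
\]
Since $I\geq0$, \eqref{eq:stability} yields
\[
0\leq4I+\int_\Sigma2P\varphi^2\leq\int_\Sigma4|\nabla_\Sigma\varphi|^2+(R_\Sigma-R_M+V)\varphi^2 .
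\]
This is \eqref{eq:spectral}.
\end{proof}

\section{Tame $4$-manifolds with nonnegative scalar curvature}\label{sec:tame}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We may assume that $M$ is connected and $\partial W\neq\emptyset$. A collar of $\partial W$ identifies the complement of a compact subset of $M$ with $\partial W\times(0,\infty)$. By Theorem \ref{thm:exhaustion}, there is a compact smooth domain $\Omega$ bounded by graph manifolds whose interior contains $M\sm(\partial W\times(1,\infty))$.

Let $Y$ be a component of $\partial W$, and let $\Sigma_Y$ be the part of $\partial\Omega$ in $Y\times(0,\infty)$. It bounds a region that contains one end of $Y\times(0,\infty)$ and misses the other. So it represents a generator of $H_3(Y\times(0,\infty);\Z)$. Hence some component $\Sigma'$ of $\Sigma_Y$ projects to $Y$ with non-zero degree, and $\|Y\|\leq\|\Sigma'\|=0$. By Proposition \ref{prop:perelman}, $Y$ is a graph manifold.
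\end{proof}

We now specialize to contractible manifolds.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By Theorem \ref{thm:tame}, $\partial W$ is a graph manifold. Suppose that none of its prime summands is aspherical. Then it is a connected sum of spherical space forms and copies of $S^1\times S^2$. So it admits a PSC metric, and Proposition \ref{prop:CMM} applies.

It remains to note that the fundamental group of an aspherical graph manifold contains $\Z^2$. Indeed, such a manifold either contains an incompressible torus or is Seifert fibered. In the second case it is finitely covered by a circle bundle over a surface of positive genus, which contains an incompressible torus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mazur}]
By Myers \cite{Myers}, the circle $S^1\times\{\mathrm{pt}\}$ is homotopic in $S^1\times S^2$ to a knot with hyperbolic complement. Attaching a $2$-handle to $S^1\times B^3$ along this knot, with framing indexed by $k\in\Z$, gives a Mazur manifold $W_k$. By Thurston's Dehn surgery theorem \cite{Thurston}, $\partial W_k$ is hyperbolic for large $|k|$. The volumes converge strictly from below to the volume of the knot complement, so infinitely many of these boundaries are distinct. By Theorem \ref{thm:tame}, the interiors of these $W_k$ carry no complete metric with $R\geq0$.

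Since $W_k\times[0,1]\cong B^5$, the manifold $W_k$ embeds in the round $S^4$; see \cite{Mazur}. Its handles have index at most two, so by Lawson--Michelsohn \cite{LM} the embedding can be chosen with strictly mean convex boundary. By B\"ar--Hanke \cite{BH}, a PSC metric with mean convex boundary can be deformed to a PSC metric with minimal boundary.
\end{proof}

\section{Non-tame contractible manifolds with uniformly PSC metrics}\label{sec:wild}

Throughout this section $n\geq4$, and homology has integer coefficients.

\subsection{Sums along circles}
We write $\nu c\cong S^1\times\mathring D^{n-1}$ for an open tubular neighborhood of an oriented framed circle $c$ in an oriented $n$-manifold. Removing $\nu c$ does not change the fundamental group, and the boundary $S^1\times S^{n-2}$ has fundamental group $\Z$. Given two disjoint such circles $c$ and $c'$, their \emph{circle sum} is formed by removing $\nu c$ and $\nu c'$ and identifying the two boundaries. We use the identity on $S^1$ and a reflection on $S^{n-2}$.

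We need the surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY} in its local form with a prescribed lower bound; see \cite{PY,Hoelzel}.

\begin{proposition}\label{prop:surgery}
Let $(X,g)$ have $R>1$. Let $U$ be a neighborhood of an embedded framed sphere of codimension at least three. Then the result of surgery on this sphere has a metric with $R>1$ that agrees with $g$ outside $U$.
\end{proposition}

A circle sum is the effect of attaching $S^1\times D^1\times D^{n-1}$ along $S^1\times\partial D^1\times D^{n-1}$. Dividing $S^1$ into two arcs divides this round handle into a $1$-handle and a $2$-handle. Thus a circle sum is a surgery of codimension $n$ followed by one of codimension $n-1$, both performed inside the two tubes. By Proposition \ref{prop:surgery}, it preserves the bound $R>1$ and changes the metric only inside the tubes.

\begin{lemma}\label{lem:exterior}
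Let $X$ be a closed oriented $n$-manifold with the homology of $S^1\times S^{n-1}$, and let the circle $a$ generate $H_1(X)$. Then $X\sm\nu a$ has the homology of a circle, and a push-off of $a$ generates its first homology.
\end{lemma}

\begin{proof}
By excision, $H_k(X,X\sm\nu a)$ is $\Z$ for $k=n-1,n$ and zero otherwise. In these two degrees the map $H_k(X)\to H_k(X,X\sm\nu a)$ is an isomorphism. For $k=n$ this is clear. For $k=n-1$ the map is intersection with $a$, and we use Poincar\'e duality. The exact sequence of the pair now gives the claim.
\end{proof}

\subsection{Constructing the blocks}

\begin{definition}
A \emph{block} is a closed oriented $n$-manifold $X$ with the homology of $S^1\times S^{n-1}$, together with disjoint oriented framed circles $a$ and $b$, such that
\begin{enumerate}
\item $a$ normally generates $\pi_1(X)$;
\item $b$ is null-homologous and has infinite order in $\pi_1(X)$.
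\end{enumerate}
\end{definition}

By (1), $a$ generates $H_1(X)$, so it too has infinite order.

Our basic block $B$ comes from the usual way of realizing a group by a PSC manifold (cf.\ \cite{Carr}). Attach two $1$-handles to the $(n+1)$-ball, orientably, and call the resulting generators $a$ and $b$. Then attach a $2$-handle along $aba^{-1}b^{-2}$. Let $B$ be the boundary. The handlebody has the homology of a circle, so $B$ has the homology of $S^1\times S^{n-1}$ by Lefschetz duality. Its fundamental group is the torsion-free group
\[
\pi_1(B)=\langle a,b\mid aba^{-1}=b^2\rangle\cong\Z[\tfrac12]\rtimes\Z .
\]
Here $b$ is a non-trivial commutator, and killing $a$ kills $b$. So $B$ is a block. It is obtained from a connected sum of two copies of $S^1\times S^{n-1}$ by surgery on a circle, so it has a metric with $R>1$.

When $n=4$ we also use blocks with torsion. For an odd prime $p$, let $Z_p$ be the mapping torus of the isometry $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$ of the lens space $L(p,1)$. These manifolds are familiar from Zeeman's twist spinning \cite{Zeeman}. The manifold $Z_p$ is oriented and locally isometric to $S^3\times\R$, so it has $R=6$. Its fundamental group is
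\[
\pi_1(Z_p)=\langle x,c\mid x^p=1,\ cxc^{-1}=x^{-1}\rangle .
\]
Since $p$ is odd, $c$ normally generates this group, and the Wang sequence shows that $Z_p$ has the homology of $S^1\times S^3$.

Fix a parallel copy $a'$ of $a$ in $B$, and let $B_p$ be the circle sum of $B$ and $Z_p$ along $a'$ and $c$. By Lemma \ref{lem:exterior} and Mayer--Vietoris, $B_p$ has the homology of $S^1\times S^3$. By van Kampen's theorem,
\[
\pi_1(B_p)=\pi_1(B)*_{a=c}\pi_1(Z_p).
\]
Thus $(B_p,a,b)$ is a block. In an amalgamated product the factors inject, and every element of finite order is conjugate into a factor \cite{Serre}. So $\pi_1(B_p)$ has elements of order $p$ and of no other prime order.

\subsection{Proofs}
Let $(X_i,a_i,b_i)$, $i\geq1$, be a sequence of blocks. Let $b_0$ be a framed circle in $X_0=S^n$. The associated \emph{chain} $M$ is obtained from $\bigsqcup_{i\geq0}X_i$ by forming the circle sum of $b_{i-1}$ and $a_i$ for every $i\geq1$. It is exhausted by the compact domains
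\[
\Omega_0=S^n\sm\nu b_0,\qquad\Omega_i=\Omega_{i-1}\cup\bigl(X_i\sm(\nu a_i\cup\nu b_i)\bigr).
\]
When every block is $B$, the resulting relations $a_ia_{i+1}a_i^{-1}=a_{i+1}^2$ are those used by Higman \cite{Higman}.

\begin{lemma}\label{lem:contractible}
Every chain $M$ is contractible.
\end{lemma}

\begin{proof}
Put $S_i=\Omega_i\cup\nu b_i$. We claim that $S_i$ is a simply connected homology sphere. This is true for $i=0$. If it holds for $S_{i-1}$, then $\Omega_{i-1}$ is simply connected. By Alexander duality, $\Omega_{i-1}$ has the homology of $S^{n-2}$, generated by a fiber sphere $\sigma_{i-1}$ of $\partial\Omega_{i-1}=S^1\times S^{n-2}$. Now
\[
S_i=\Omega_{i-1}\cup_{S^1\times S^{n-2}}(X_i\sm\nu a_i).
\]
Van Kampen's theorem gives $\pi_1(S_i)=\pi_1(X_i)/\langle\!\langle a_i\rangle\!\rangle=1$. By Lemma \ref{lem:exterior}, the map
\[
H_k(S^1\times S^{n-2})\to H_k(\Omega_{i-1})\oplus H_k(X_i\sm\nu a_i)
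\]
is an isomorphism for $1\leq k\leq n-2$, and its target vanishes for larger $k$. By Mayer--Vietoris, $S_i$ is a homology sphere. This proves the claim.

Next we show that $H_{n-2}(\Omega_{i-1})\to H_{n-2}(\Omega_i)$ is zero. The class of $\sigma_{i-1}$ in $H_{n-2}(\Omega_i)\cong\Z$ is its linking number with $b_i$ in $S_i$. By Lemma \ref{lem:exterior}, $\sigma_{i-1}$ bounds an $(n-1)$-chain $F$ in $X_i\sm\nu a_i$. Capping $F$ with a normal disk of $a_i$, which misses $b_i$, gives a cycle in $X_i$. This cycle has intersection number zero with the null-homologous circle $b_i$. Hence $F\cdot b_i=0$, as required.

Passing to the direct limit, $M$ is simply connected and acyclic, and so it is contractible.
\end{proof}

\begin{lemma}\label{lem:infinity}
Put $G_i=\pi_1(X_i)$. Then
\[
\pi_1(M\sm\Omega_i)=G_{i+1}*_{b_{i+1}=a_{i+2}}G_{i+2}*_{b_{i+2}=a_{i+3}}\cdots .
\]
This group is non-trivial. For every compact $K$ with $\Omega_0\subset K\subset\Omega_i$, it injects into $\pi_1(M\sm K)$. In particular, $M$ is not simply connected at infinity.
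\end{lemma}

\begin{proof}
The formula follows from van Kampen's theorem. All the $a_j$ and $b_j$ with $j\geq1$ have infinite order, so each amalgamation is along a subgroup $\Z$ of both factors. Hence the factors inject, and so does $\pi_1(M\sm\Omega_i)\to\pi_1(M\sm\Omega_0)$. This last map factors through $\pi_1(M\sm K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Let $M$ be a chain in which each block is $B$ or, if $n=4$, one of the $B_p$. By Lemmas \ref{lem:contractible} and \ref{lem:infinity}, $M$ is contractible and not simply connected at infinity. So it is not homeomorphic to $\R^n$.

To construct the metric, fix one metric on $B$ with $R>1$. Fix also tubes $\nu a$, $\nu a'$ and $\nu b$ with disjoint closures, and let $d>0$ be the distance from $\nu b$ to $\nu a\cup\nu a'$. The manifold $M$ is built from a round unit sphere, copies of $B$ and copies of the $Z_p$ by circle sums in pairwise disjoint tubes. Applying Proposition \ref{prop:surgery} to each sum gives a metric on $M$ with $R>1$ that is unchanged outside the tubes.

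A path leaving every compact set must run from $\nu a\cup\nu a'$ to $\nu b$ through the unchanged part of infinitely many copies of $B$. Each such passage has length at least $d$, so the metric is complete. If every block is $B$, we use the same modification at every junction between two copies of $B$. The metric is then periodic outside a compact set, so it has bounded curvature and positive injectivity radius. This proves the second assertion.

Now let $n=4$. For each non-empty set $\mathcal P$ of odd primes, choose a chain $M_{\mathcal P}$ whose blocks are the $B_p$ with $p\in\mathcal P$, each occurring infinitely often. Call a prime $p$ \emph{persistent} for a manifold $M$ if there is a compact set $K_0$ with the following property: for all compact $K'\supset K\supset K_0$, some loop in $M\sm K'$ has order exactly $p$ in $\pi_1(M\sm K)$. The set of persistent primes is a homeomorphism invariant.

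By Lemma \ref{lem:infinity}, the primes that occur as orders of elements of $\pi_1(M_{\mathcal P}\sm\Omega_i)$ are exactly those in $\mathcal P$, for every $i$. By the same lemma, orders are preserved in $\pi_1(M_{\mathcal P}\sm K)$ whenever $\Omega_0\subset K\subset\Omega_i$. Hence the set of persistent primes of $M_{\mathcal P}$ is $\mathcal P$. The uncountably many manifolds $M_{\mathcal P}$ are therefore pairwise non-homeomorphic.
\end{proof}

\end{document}
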